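\documentclass{amsart}

\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Z}{\mathbb{Z}}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[A criterion for Beilinson--Bernstein localization]{A criterion for Beilinson--Bernstein localization on a projective manifold}
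\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Flag varieties are the only complex projective manifolds known to be $\D$--affine.
We determine what this property means for the tangent bundle.
The article contains
\begin{itemize}
\item a proof that every $\D$--affine projective manifold is Fano with big and nef tangent bundle,
\item the resulting criterion that localization holds for some twist of $\D$ if and only if the tangent bundle is big and nef,
\item a proof that the $\D$--affine projective manifolds of dimension at most $5$ are exactly the flag varieties,
\item a proof that each dimension admits only finitely many $\D$--affine projective manifolds, and
\item a version of the nefness theorem for logarithmic differential operators along a free divisor.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Localization theorem beyond flag varieties}

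Throughout, a projective manifold is a connected smooth projective variety $X$ over $\C$ of dimension $n\ge1$.
We write $\O$, $\Theta$, and $\D$ for its sheaves of regular functions, vector fields, and differential operators.
Modules over sheaves of operators are left modules and quasi--coherent over $\O$.
One calls $X$ $\D$--affine if every $\D$--module is generated over $\D$ by its global sections and has no higher cohomology.
In that case $\Gamma(X,-)$ identifies $\D$--modules with modules over the ring $\Gamma(X,\D)$.
The same definition applies to the twisted sheaves $\D_\lambda$, $\lambda\in\C\otimes\Pic(X)$, recalled in Section \ref{s:gen}.
By the localization theorem of A.~Beilinson and J.~Bernstein \cite{BB81}, flag varieties $G/P$ are $\D$--affine.
Which other projective manifolds admit such a theorem is an open problem, and one expects that there are none.

J.F.~Thomsen \cite{Tho97} confirms the expectation for toric manifolds.
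A.~Langer \cite{Lan19} confirms it for surfaces.
In arbitrary dimension he proves that a $\D$--affine projective manifold is uniruled and algebraically simply connected, and that its images under fibrations are $\D$--affine.
To our knowledge, the classification has been open from dimension $3$ on, and $\D$--affine manifolds were not known to be Fano.
Positive characteristic behaves differently: for operators with divided powers, even $\Gr(2,4)$ fails to be $\D$--affine in odd characteristic \cite{Rac26}.

There is a second conjectural description of flag varieties.
A vector bundle $\T$ is called nef, or big, if the tautological class $\zeta$ on the bundle $\PP(\T)$ of its rank one quotients is so.
F.~Campana and T.~Peternell \cite{CP91} conjecture that every Fano manifold with nef tangent bundle is a flag variety.
A.~Kanemitsu \cite{Kan16,Kan17} proves this for Picard number $\rho(X)>n-5$; see \cite{MOSWW15} for the earlier work on which he builds.
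If $\Theta$ is big and nef then $T^*X$ is a conical symplectic resolution.
For these, T.~Braden, N.~Proudfoot, and B.~Webster \cite{BPW16} prove localization at sufficiently positive twists.
No implication from localization to nefness seems to have been known.

M.~Schulze \cite{Sch07} studies the related problem of generating logarithmic differential operators by vector fields.
He turns the generation of a sheaf of operators into a property of the symmetric algebra of vector fields.
The obstacle on the way is that leading symbols may cancel, and he excludes this by a torsion freeness hypothesis.
We consider global operators as generators.
Localization makes them generate $\D$, and we deduce from this a property of $\Sym_\O\Theta$, namely nefness of $\Theta$.
Here cancellation of symbols cannot be excluded.
We bypass it by reducing modulo a prime, where the symmetric algebra lies in the centre of the algebra of operators.
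This centre is the basis of the localization theory in \cite{BMR08,Kal08}, and its use to prove statements in characteristic zero is familiar from \cite{BK07}.

The following questions arise:
\begin{itemize}
\item Is every $\D$--affine projective manifold Fano?
\item Which projective manifolds are $\D_\lambda$--affine for some $\lambda$?
\item Is every $\D$--affine projective manifold a flag variety?
\end{itemize}
Theorem \ref{t:main} answers the first two in all dimensions.
Corollary \ref{c:flag} answers the third for $\rho(X)>n-5$, and in particular for $n\le5$.
We do not settle the third question in general; we reduce it to the Campana--Peternell conjecture for manifolds with big tangent bundle.

\section{Global generation of differential operators}\label{s:gen}

Let $E\subset X$ be a free divisor, that is, a reduced divisor for which the sheaf
\[
\T=\Der(\log E)=\{\theta\in\Theta\mid\theta(\I_E)\subset\I_E\}
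\]
is locally free.
Let $\V=\O[\T]\subset\D$ be the subalgebra generated by $\O$ and $\T$.
By a theorem of F.J.~Calder\'on--Moreno \cite{Cal99}, reproved in \cite[\S2]{Sch07}, this is the algebra of all logarithmic differential operators along $E$.
We allow $E=\emptyset$.
Then $\T=\Theta$ and $\V=\D$, which is the only case needed in Section \ref{s:main}.

The algebra $\V$ is the enveloping algebra of the Lie algebroid $\T$.
In this form it is defined on a smooth scheme over any ring, for any locally free $\T\subset\Theta$ closed under brackets, and it commutes with base change.
For the order filtration $F$, the Poincar\'e--Birkhoff--Witt theorem \cite{Rin63} gives
\[
\gr^F\V=\Sym_\O\T.
\]

A twist is an expression $\lambda=\sum_{i=1}^r\lambda_iL_i$ with scalars $\lambda_i$ and line bundles $L_i$.
Fix a finite affine open cover $(U_a)$ on which $\T$ and the $L_i$ are free, and let $g_{i,ab}$ be transition functions of $L_i$.
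The closed forms
\[
\omega_{ab}=\sum_i\lambda_i\frac{dg_{i,ab}}{g_{i,ab}}
\]
are a cocycle.
The automorphisms of $\V|_{U_a\cap U_b}$ given by
\begin{equation}\label{e:glue}
f\mapsto f,\qquad\theta\mapsto\theta+\omega_{ab}(\theta)\qquad(f\in\O,\ \theta\in\T)
\end{equation}
therefore glue the $\V|_{U_a}$ to a filtered algebra $\V_\lambda$ with $\gr^F\V_\lambda=\Sym_\O\T$.
For $E=\emptyset$ this is $\D_\lambda$.

For subrings $B$ and $R$ of a ring, $B\cdot R$ denotes the additive span of the products $Pf$ with $P\in B$ and $f\in R$.
Put $A=\Gamma(X,\V_\lambda)$.
We call $\V_\lambda$ globally generated if it is so as a right $\O$--module, that is, if
\[
\V_\lambda(U)=A\cdot\O(U)
\]
for all affine open $U\subset X$.

\begin{prp}\label{p:exact}
Assume that $\Gamma(X,-)$ is exact on $\V_\lambda$--modules.
Then
\begin{enumerate}
\item $\V_\lambda$ is globally generated, and
\item $\T$ is big.
\end{enumerate}
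\end{prp}

\begin{proof}
(1) Let $j\colon U\to X$ be the inclusion of an affine open set.
Consider the morphism of left $\V_\lambda$--modules
\[
\V_\lambda\otimes_\C\O(U)\longrightarrow j_*(\V_\lambda|_U),\qquad P\otimes f\mapsto Pf.
\]
For affine open $W\subset X$, the intersection $U\cap W$ is affine and $\O(U\cap W)=\O(W)\cdot\O(U)$, as $X$ is separated.
This gives
\[
\V_\lambda(U\cap W)=\V_\lambda(W)\cdot\O(U\cap W)=\V_\lambda(W)\cdot\O(U),
\]
so the morphism is surjective.
Since $\Gamma(X,-)$ is exact and commutes with direct sums, $A\otimes_\C\O(U)\to\V_\lambda(U)$ is surjective.

(2) Let $H$ be a very ample line bundle.
Evaluation of its sections gives a surjection
\[
(\V_\lambda\otimes_\O H^{-1})\otimes_\C\Gamma(X,H)\longrightarrow\V_\lambda.
\]
The section $1$ lifts, so $\V_\lambda\otimes_\O H^{-1}$ has a non--zero global section.
Its symbol is a non--zero section of $\Sym^k\T\otimes H^{-1}$ for some $k$.
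Let $h$ be the pullback of the class of $H$ to $\PP(\T)$.
Then $k\zeta-h$ is effective, and $\zeta+mh$ is ample for $m\gg0$.
Therefore
\[
(mk+1)\zeta=m(k\zeta-h)+(\zeta+mh)
\]
is big.
\end{proof}

Part (2) is a standard argument; compare \cite{Hsi15,Mal21}.
The use of part (1) is that global generation is certified by finitely many identities.
The next lemma holds over any base ring.

\begin{lem}\label{l:finite}
Let $U$ be an affine open set and $\theta_1,\dots,\theta_n$ a basis of $\T(U)$.
Let $B\subset\V(U)$ be a subring, containing $1$, such that $\theta_1,\dots,\theta_n\in B\cdot\O(U)$.
Then $\V(U)=B\cdot\O(U)$.
\end{lem}

\begin{proof}
The group $B\cdot\O(U)$ is stable under left multiplication by $B$ and right multiplication by $\O(U)$.
For $P\in B$ and $f\in\O(U)$ it therefore contains
\[
Pf\theta_j=P\theta_jf-P\theta_j(f).
\]
So it is a right ideal of $\V(U)$, and it contains $1$.
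\end{proof}

\begin{exa}\label{x:gg}
If $\T$ is generated by global sections then $\V$ is globally generated, by Lemma \ref{l:finite} and the relation $f\xi=\xi f-\xi(f)$.
In particular, $\D$ is globally generated on an abelian variety, where $\Theta$ is nef but not big.
So part (2) of Proposition \ref{p:exact} does not follow from part (1).
\end{exa}

In an identity $\theta=\sum_lP_lf_l$ the global operators $P_l$ may have large order, with leading symbols that cancel.
For this reason, grading by $F$ gives no direct information on $\T$.

\section{Symmetric algebra of vector fields as a centre}

Until the end of Proposition \ref{p:charp}, let $X$ be a connected smooth projective variety of dimension $n$ over $\F_p$.
Let $\T\subset\Theta$ be a locally free subsheaf of rank $n$ which is closed under brackets and under the $p$--fold composite $\theta\mapsto\theta^{[p]}$.
Here $\D$ denotes the enveloping algebra of $\Theta$, without divided powers.
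The enveloping algebra $\V$ of $\T$ embeds in $\D$, since $\Sym_\O\T\to\Sym_\O\Theta$ is injective.
Let $\lambda$ be a twist with all $\lambda_i\in\F_p$.

\begin{lem}\label{l:centre}
There is a homomorphism of sheaves of rings
\[
\psi\colon\Sym_\O\T\longrightarrow\V_\lambda
\]
with central image, such that $\psi(f)=f^p$ for $f\in\O$.
It makes $\V_\lambda$ a locally free $\Sym_\O\T$--module of rank $p^{2n}$.
\end{lem}

\begin{proof}
On $U_a$ we have $\V_\lambda=\V\subset\D$.
For $\theta\in\T$ put
\[
\psi(\theta)=\theta^p-\theta^{[p]}\in\V.
\]
By \cite[\S1.3]{BMR08}, this element is central in $\D$, depends additively on $\theta$, and satisfies $\psi(f\theta)=f^p\psi(\theta)$.
This defines $\psi$ on $U_a$.
For a non--zero homogeneous $s\in\Sym_\O\T$, the symbol of $\psi(s)$ is $s^p$.

Locally, choose a basis $\theta_1,\dots,\theta_n$ of $\T$ and a basis $x_1,\dots,x_{p^n}$ of $\O$ over its subring of $p$--th powers.
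The $p^{2n}$ elements
\[
x_\beta\theta_1^{\alpha_1}\cdots\theta_n^{\alpha_n},\qquad 0\le\alpha_j<p,
\]
form a basis of $\Sym_\O\T$ over its subring of $p$--th powers.
By induction on the order, the same expressions form a basis of $\V$ over $\Sym_\O\T$ acting through $\psi$.

Finally, represent $\lambda_i$ by an integer $m_i$ and put $g=\prod_ig_{i,ab}^{m_i}$.
Then $\omega_{ab}=dg/g$, and the automorphism \eqref{e:glue} is $P\mapsto g^{-1}Pg$.
It fixes central elements, so the local maps $\psi$ glue.
\end{proof}

We shall need I.~Kaplansky's solution of the Kurosh problem for algebras with a polynomial identity: a finitely generated algebra over a field which satisfies a polynomial identity, and all of whose elements are algebraic, has finite dimension \cite[\S6.4]{Her68}.

\begin{lem}\label{l:kurosh}
Let $\Sigma$ be an integral scheme over $\F_p$ such that $\Gamma(\Sigma,\O_\Sigma)$ is finite.
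Let $\B$ be an $\O_\Sigma$--algebra which is locally free of finite rank $r$.
Then every finitely generated subring of $\Gamma(\Sigma,\B)$ is finite.
\end{lem}

\begin{proof}
Left multiplication by $b\in\Gamma(\Sigma,\B)$ is an endomorphism of the vector bundle $\B$.
Its characteristic polynomial has coefficients in the finite field $\Gamma(\Sigma,\O_\Sigma)$.
By the Cayley--Hamilton theorem, $b$ is algebraic over $\F_p$.
Left multiplication also embeds $\Gamma(\Sigma,\B)$ in the ring of $r\times r$ matrices over the function field of $\Sigma$, which satisfies a polynomial identity.
Now apply Kaplansky's theorem.
\end{proof}

\begin{prp}\label{p:charp}
Let $A_0\subset\Gamma(X,\V_\lambda)$ be a finitely generated subring such that $\V_\lambda(U_a)=A_0\cdot\O(U_a)$ for all $a$.
Then $\T$ is nef.
\end{prp}

\begin{proof}
Otherwise $\zeta$ has negative degree on an integral curve in $\PP(\T)$.
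Normalizing it gives a projective curve $C$, a finite morphism $c\colon C\to X$, and a surjection $c^*\T\to N$ onto a line bundle of negative degree.
The surjection defines a morphism
\[
\Sigma=\Spec_C\bigoplus_{j\ge0}N^j\longrightarrow M=\Spec_X\Sym_\O\T.
\]
The surface $\Sigma$ is integral.
Since $\deg N<0$, the ring $\Gamma(\Sigma,\O_\Sigma)=\Gamma(C,\O_C)$ is finite.
By Lemma \ref{l:centre}, $\V_\lambda$ defines a locally free algebra of rank $p^{2n}$ on $M$.
Let $\B$ be its pullback to $\Sigma$.
By Lemma \ref{l:kurosh}, the image $B_0$ of $A_0$ in $\Gamma(\Sigma,\B)$ is finite.

Choose $U=U_a$ meeting $c(C)$, and put
\[
R=\O(U),\qquad R'=\O_C(c^{-1}U),\qquad R''=\bigoplus_{j\ge0}\Gamma(c^{-1}U,N^j).
\]
The sections of $\B$ over the affine open set $\Spec R''\subset\Sigma$ form the ring
\[
B=\V_\lambda(U)\otimes_{\psi,\,\Sym_R\T(U)}R''.
\]
As $c^*\T\to N$ is surjective, $R''$ is generated as an $R'$--module by the image of $\Sym_R\T(U)$.
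Thus $B$ is generated as an $R'$--module by the image of $\V_\lambda(U)$.

Let $x_1,\dots,x_s$ generate $R$ as a module over its subring $\psi(R)$ of $p$--th powers.
By hypothesis, $\V_\lambda(U)$ is additively spanned by the elements $Px_\beta\psi(f)$ with $P\in A_0$ and $f\in R$.
In $B$ we have
\[
Px_\beta\psi(f)\otimes1=(P\otimes1)(x_\beta\otimes1)(1\otimes c^*f).
\]
Hence the finite set $\{b\,(x_\beta\otimes1)\mid b\in B_0,\ 1\le\beta\le s\}$ generates $B$ over $R'$.
On the other hand, $B$ is locally free of positive rank over $R''$, so it contains $R''$.
Since $R'$ is Noetherian and $R''$ is not a finite $R'$--module, this is a contradiction.
\end{proof}

We return to the complex numbers and to the notation of Section \ref{s:gen}.

\begin{thm}\label{t:nef}
Let $E$ be a free divisor in a projective manifold $X$.
If $\V_\lambda$ is globally generated for some twist $\lambda$ then $\Der(\log E)$ is nef.
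\end{thm}

\begin{proof}
Choose bases $\theta_{a,1},\dots,\theta_{a,n}$ of $\T(U_a)$.
By hypothesis there are global sections $P_1,\dots,P_m$ of $\V_\lambda$ and functions $f_{a,j,l}\in\O(U_a)$ with
\begin{equation}\label{e:cert}
\theta_{a,j}=\sum_{l=1}^mP_l|_{U_a}\,f_{a,j,l}
\end{equation}
in $\V_\lambda(U_a)=\V(U_a)$, for all $a$ and $j$.

The data $X$, $E$, $U_a$, $\lambda_i$, $g_{i,ab}$, $\theta_{a,j}$, $P_l$, and $f_{a,j,l}$, together with the identities \eqref{e:cert}, are defined over a finitely generated subring $S\subset\C$.
After enlarging $S$, we may assume that $X_S$ is smooth and projective over $S$ with geometrically connected fibres, and that $E_S$ is a relative effective Cartier divisor.
Let $\T_S$ be the kernel of the natural map
\[
\Theta_{X_S/S}\longrightarrow\O_{E_S}(E_S).
\]
We may further assume that the $\theta_{a,j}$ are local bases of $\T_S$ and, by generic flatness, that the cokernel of this map is flat over $S$.
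Then $\T_S$ commutes with base change.
On each fibre it consists of the vector fields that preserve the ideal of the divisor.
It is therefore closed under brackets and, in characteristic $p$, under $\theta\mapsto\theta^{[p]}$.

There is a homomorphism $S\to\F_p$ for some prime $p$.
Indeed, a maximal ideal of $S\otimes\Q$ gives a homomorphism $S\to\Z[\alpha,1/d]$ with $\alpha$ an algebraic integer and $d\ge1$, and the minimal polynomial of $\alpha$ has a root modulo infinitely many primes.
Consider the corresponding fibre $X_p$.
The reduced coefficients $\lambda_i$ lie in $\F_p$.
Let $A_0$ be the ring generated by the reductions of $P_1,\dots,P_m$.
By \eqref{e:cert} and Lemma \ref{l:finite}, it satisfies the hypothesis of Proposition \ref{p:charp}.
So the restriction of $\T_S$ to $X_p$ is nef.

Let $\eta$ be a class on $\PP(\T_S)$ which is ample over $S$.
For every $k\ge1$, the class $k\zeta+\eta$ is ample on the fibre over $\F_p$.
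Ampleness is an open condition on the base, so $k\zeta+\eta$ is ample on the generic fibre, and hence on $\PP(\T)$.
Dividing by $k$ and letting $k\to\infty$ shows that $\zeta$ is nef on $\PP(\T)$.
\end{proof}

\begin{cor}\label{c:log}
Let $E$ be a free divisor in a projective manifold $X$.
If $\Gamma(X,-)$ is exact on $\V_\lambda$--modules for some twist $\lambda$ then $\Der(\log E)$ is big and nef.
\end{cor}

\begin{proof}
Combine Proposition \ref{p:exact} and Theorem \ref{t:nef}.
\end{proof}

\section{Tangent bundle of $\D$--affine manifolds}\label{s:main}

From now on $E=\emptyset$, unless stated otherwise.
Besides the basepoint--free theorem and Kawamata--Viehweg vanishing \cite{KM98}, we use two results.

The first is due to J.-P.~Demailly, T.~Peternell, and M.~Schneider \cite[\S2, Prop.\,3.10]{DPS94}.
If $\Theta$ is nef then either $c_1(X)^n>0$ and $X$ is Fano, or all Chern numbers of $X$ vanish.

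The second is \cite[Cor.\,B.1]{BPW16}: every conical symplectic resolution has quantizations for which global sections give an equivalence of abelian categories.
For $T^*X$, quantizations and their good modules correspond to twisted sheaves of differential operators on $X$ and their coherent modules \cite[\S4]{BPW16}.
This result enters only in the implication from (3) to (1) below.

\begin{thm}\label{t:main}
For a projective manifold $X$, the following conditions are equivalent:
\begin{enumerate}
\item $X$ is $\D_\lambda$--affine for some twist $\lambda$.
\item $\Gamma(X,-)$ is exact on $\D_\lambda$--modules for some twist $\lambda$.
\item The tangent bundle of $X$ is big and nef.
\end{enumerate}
They imply that $X$ is Fano.
In particular, every $\D$--affine projective manifold is Fano with big and nef tangent bundle.
\end{thm}

\begin{proof}
Condition (1) implies (2) by definition, and (2) implies (3) by Corollary \ref{c:log}.

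Assume (3).
Then $\zeta^{2n-1}>0$ on $\PP(\Theta)$.
This is a Chern number of $X$, so $X$ is Fano by \cite{DPS94}.

We recall why $T^*X$ is a conical symplectic resolution; compare \cite{MOSWW15}.
The canonical class of $\PP(\Theta)$ is $-n\zeta$, so $\zeta$ is semiample by the basepoint--free theorem.
Thus, for some $k\ge1$, there are sections $s_1,\dots,s_r$ of $\Sym^k\Theta$ whose common zero set in $T^*X$ is the zero section.
The induced morphism $T^*X\to X\times\C^r$ is finite, so $T^*X\to\C^r$ is projective.
By Stein factorization, the ring
\[
R=\Gamma(T^*X,\O)=\bigoplus_{k\ge0}\Gamma(X,\Sym^k\Theta)
\]
is finitely generated, and $T^*X\to\Spec R$ is projective with connected fibres.
This morphism is birational since $\zeta$ is big.
Scaling the fibres of $T^*X$ acts with weight $1$ on the symplectic form and defines the grading of $R$, for which $R_0=\C$.
So $T^*X$ is a conical symplectic resolution.

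Since $X$ is Fano, twisted sheaves of differential operators are classified by $H^2(X,\C)=\C\otimes\Pic(X)$, and each is some $\D_\lambda$.
By \cite{BPW16} there is a twist $\lambda$ such that coherent $\D_\lambda$--modules are generated by their global sections and $\Gamma(X,-)$ is exact on them.
Both properties pass to all $\D_\lambda$--modules, which are directed unions of coherent ones.
The \v Cech resolution for an affine cover consists of $\D_\lambda$--modules, so exactness implies the vanishing of higher cohomology.
This proves (1).
\end{proof}

By Theorem \ref{t:main}, the following two statements are equivalent in each dimension: every projective manifold that is $\D_\lambda$--affine for some $\lambda$ is a flag variety; the Campana--Peternell conjecture holds for manifolds with big tangent bundle.
The known cases of that conjecture now give a classification.

\begin{cor}\label{c:flag}
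Let $X$ be a projective manifold satisfying one of the following conditions:
\begin{enumerate}
\item $\rho(X)>n-5$, which is automatic for $n\le5$.
\item $X$ is horospherical.
\item $X$ is a complete intersection in a projective space.
\end{enumerate}
Then $X$ is $\D$--affine if and only if it is a flag variety.
Moreover, if $X$ is $\D_\lambda$--affine for some twist $\lambda$ then it is a flag variety.
\end{cor}

\begin{proof}
Flag varieties are $\D$--affine by \cite{BB81}.
If $X$ is $\D_\lambda$--affine then it is Fano with nef tangent bundle by Theorem \ref{t:main}.
Such a manifold is a flag variety by \cite{Kan16,Kan17} in case (1) and by \cite{Li15} in case (2).
It is also rationally connected \cite{KMM92}, and $H^1(\PP^1,c^*\Theta)=0$ for every $c\colon\PP^1\to X$.
A complete intersection with these two properties is homogeneous by \cite{Pan13}, which settles case (3).
\end{proof}

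The next consequences hold without restrictions on $X$.

\begin{cor}\label{c:rigid}
Let $X$ be a $\D_\lambda$--affine projective manifold.
\begin{enumerate}
\item $H^i(X,\Sym^k\Theta)=0$ for all $i\ge1$ and $k\ge0$.
\item $\gr^F\Gamma(X,\D_\lambda)=\Gamma(T^*X,\O)$, and this algebra is finitely generated.
\item Up to isomorphism, there are only finitely many such $X$ in each dimension.
\end{enumerate}
\end{cor}

\begin{proof}
We have $H^i(X,\Sym^k\Theta)=H^i(\PP(\Theta),\O(k\zeta))$ and $k\zeta=K_{\PP(\Theta)}+(k+n)\zeta$.
So (1) follows from Theorem \ref{t:main} and Kawamata--Viehweg vanishing.
By induction on $k$ it gives $H^1(X,F_k\D_\lambda)=0$, and hence the equality in (2).
Finite generation was shown in the proof of Theorem \ref{t:main}.

By \cite{KMM92}, all Fano manifolds of dimension $n$ occur as fibres of one smooth projective family over a base of finite type.
The locus where the fibre satisfies $H^1(\Theta)=0$ is Zariski open, so it has finitely many connected components.
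By Kodaira--Spencer rigidity, the isomorphism class of the fibre is locally constant on this locus in the classical topology.
Together with (1) for $k=1$, this proves (3).
\end{proof}

What remains of the classification problem is a global form of the generation problem studied in \cite{Sch07}.

\begin{prp}\label{p:fields}
A $\D$--affine projective manifold $X$ is a flag variety if and only if the algebra $\Gamma(X,\D)$ is generated by vector fields.
\end{prp}

\begin{proof}
For flag varieties, generation by vector fields is proved in \cite[\S3]{BoB82}.
Conversely, assume that $\Gamma(X,\Theta)$ generates $\Gamma(X,\D)$.
Let $\I$ be the ideal sheaf of a closed orbit of $\Aut^0(X)$.
It is stable under $\O$ and $\Gamma(X,\Theta)$, and hence under $\D$ by Proposition \ref{p:exact} (1).
As $\O$ is a simple $\D$--module, $\I=0$.
So $X$ is homogeneous.
Being Fano, it is a flag variety.
\end{proof}

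\section{Examples of big bundles that are not nef}

The conditions recalled in the first section, even together with bigness of $\Theta$ and the Fano property, do not suffice for localization.

\begin{exa}
Let $X$ be the quintic del Pezzo threefold, a smooth linear section of $\Gr(2,5)$ of codimension $3$.
It is Fano of Picard number $1$, and its tangent bundle is big \cite{HLS22}.
It contains lines with normal bundle $\O(1)\oplus\O(-1)$ \cite{FN89}, so $\Theta$ is not nef.
By Theorem \ref{t:nef}, no $\D_\lambda$ is globally generated.
By Proposition \ref{p:exact}, for every twist $\lambda$ some $\D_\lambda$--module has non--zero first cohomology.
\end{exa}

For free hyperplane arrangements, Theorem \ref{t:nef} decides global generation completely.

\begin{exa}
Let $E\subset\PP^n$ be the projectivization of a non--empty free central arrangement in $\C^{n+1}$ with exponents $1,d_1,\dots,d_n$.
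Splitting off the Euler vector field gives
\[
\Der(\log E)\cong\O(1-d_1)\oplus\dots\oplus\O(1-d_n).
\]
This bundle is nef if and only if all $d_i\le1$, and then it is generated by global sections.
By Theorem \ref{t:nef} and Example \ref{x:gg}, the algebra of logarithmic differential operators along $E$ is globally generated if and only if all $d_i\le1$.
For three concurrent lines in $\PP^2$, the bundle $\Der(\log E)\cong\O(1)\oplus\O(-1)$ is big, but no $\V_\lambda$ is globally generated.
\end{exa}

\end{document}
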